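# Artin's conjecture over large residue fields and the Kato–Kuzumaki conjecture for $p$-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that forms of degrees $d_1,\dots,d_s$ in more than $\sum d_i^2$ variables over a $p$-adic field have a common nontrivial zero once the residue field has enough elements. The threshold depends only on the degrees, and not on $p$ or the ramification. It follows that every $p$-adic field has the property $C_2^0$, as conjectured by Kato and Kuzumaki in 1986.

## 1. Introduction

A *$p$-adic field* is a finite extension of $\mathbb Q_p$. A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables has a nontrivial zero. Artin conjectured that $p$-adic fields are $C_2$. This holds in degrees $2$ and $3$, but Terjanian [Te] found a quartic counterexample over $\mathbb Q_2$. In fact no $p$-adic field is $C_i$ for any $i$ [ArK, Al]. Two corrected forms of the conjecture have remained open.

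**Large residue fields.** Ax and Kochen [AK] proved the conjecture, for given degrees, when the residue *characteristic* is large. This says nothing about a fixed $p$. Assuming only that the *cardinality* of the residue field is large, the conjecture was known for:

- one form of degree $5$ (Birch–Lewis [BL]), or of degree $7$ or $11$ (Laxton–Lewis [LL]);
- systems of quadratic forms (Heath-Brown [HB1]);
- one cubic and one quadratic form (Zahid [Za]).

Heath-Brown [HB2] raised the case of systems of cubic forms. For a form of arbitrary degree over $\mathbb Q_p$, with $p$ arbitrary, Wooley [Wo] showed that more than $d^{2^d}$ variables suffice. Kartas [Kar2] obtained the bound $d^2$ over certain perfectoid fields.

**Zero-cycles.** Kato and Kuzumaki [KK] say that a field is $C_i^j$ if the following holds. For every finite extension $E$ and every hypersurface $X\subset\mathbb P^N_E$ of degree $d$ with $d^i\le N$, the Milnor group $K_j(E)$ is generated by norms from finite extensions over which $X$ has a point. For $j=0$ this says that $X$ has a zero-cycle of degree $1$.

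Their conjecture predicts that $p$-adic fields are $C_0^2$, $C_1^1$ and $C_2^0$. The first property is classical, and Wittenberg [Wi] proved the second. The third was known for hypersurfaces of prime degree [KK] and in the cases implied by the results above. Gambardella and Kartas [GK] recently proved $C_1^{r+1}$ for $\mathbb Q_p((t_1))\cdots((t_r))$.

We settle both problems.

**Theorem A.** *For all positive integers $d_1,\dots,d_s$ there is a number $q_0$ with the following property. Let $K$ be a $p$-adic field, for any $p$, whose residue field has at least $q_0$ elements. Then any forms over $K$ of degrees $d_1,\dots,d_s$ in $n>\sum d_i^2$ variables have a common nontrivial zero in $K^n$.*

The bound on $n$ is optimal for every $K$: take reduced norms of central division algebras of degrees $d_i$, in disjoint sets of variables. The proof does not give an explicit $q_0$, although the underlying result on congruences, Theorem 3.2, is explicit.

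**Theorem B.** *Every $p$-adic field $K$ is $C_2^0$. More precisely, forms over $K$ of degrees $d_1,\dots,d_s$ in more than $\sum d_i^2$ variables have a common nontrivial zero in every unramified extension of degree at least $\log_2q_0$. Every algebraic extension of $\mathbb Q_p$ with infinite residue field is $C_2$.*

**Theorem C.** *Let $K$ be a $p$-adic field and $r\ge0$.*

1. *Every field of transcendence degree $r$ over $K$ is $C_{r+2}^0$.*
2. *The field $K((t_1))\cdots((t_r))$ is $C_i^j$ whenever $i+j\ge r+2$. This is the full range predicted by Kato and Kuzumaki.*

### The method

The idea of looking for a geometrically irreducible subvariety comes from Kollár's proof of Ax's conjecture in characteristic zero [Ko], which our argument resembles in outline. He places an arbitrarily singular scheme in an auxiliary space where the degree inequality yields a vanishing theorem. Vanishing gives a connectedness theorem, and connectedness gives the subvariety.

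We work with a variety $U$, over the residue field, of solutions of the equations modulo powers of $p$. Kollár's tools, resolution and Kawamata–Viehweg vanishing, are unavailable there. Moreover, the equations of $U$ have very large degree. We therefore use Artin's vanishing theorem, which sees only the *number* of equations. Our auxiliary space is the space of polynomial solutions $x(T)$, where the count of Tsen and Lang [La] turns the degree inequality into a surplus of variables.

The resulting connectedness theorem, Theorem 3.1, forces $U$ to contain a geometrically irreducible subvariety. It also bounds the Frobenius weights of $U$ from below, linearly in the ramification index. This is what makes $q_0$ uniform. Using Frobenius eigenvalues on cohomology with supports to find points is in the spirit of Esnault [Es].

## 2. Three lemmas on étale cohomology

Let $k=\mathbb F_q$ have characteristic $p$. Fix a prime $\ell\ne p$ and an embedding $\overline{\mathbb Q}_\ell\subset\mathbb C$. Schemes are separated and of finite type over $k$ or $\bar k$. Cohomology is taken over $\bar k$, with coefficients $\mathbb Q_\ell$ unless others are shown. "Eigenvalue" means eigenvalue of the geometric Frobenius $\mathrm{Fr}$. Put $\beta(V)=\sum_i\dim H^i(V)$.

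We use these facts about perverse sheaves [BBD, §§2.2, 4.1].

- If $j$ is an affine open immersion, then $j_!$ and $Rj_*$ preserve perversity.
- If $P$ is perverse on an affine scheme $V$, then $H^i(V,P)=0$ for $i>0$ and $H^i_c(V,P)=0$ for $i<0$ (Artin vanishing).
- If $\iota$ is a closed immersion, then $\iota^!$ preserves ${}^pD^{\ge0}$. Also ${}^pD^{\ge0}(B)\subset D^{\ge-\dim B}(B)$.

Let $V\subset\mathbb A^N$ be defined by $f_1=\dots=f_r=0$. For $I\subset\{1,\dots,r\}$, let $D_I$ be the open set where $\prod_{i\in I}f_i\neq0$. Let $G_I$ be the extension by zero of the constant sheaf on $D_I$. Then $G_I[N]$ is perverse, and there is an exact sequence of sheaves on $\mathbb A^N$:

$$
0\to G_{\{1,\dots,r\}}\to\dots\to\bigoplus_{|I|=1}G_I\to G_\emptyset\to\mathbb Q_{\ell,V}\to0. \tag{1}
$$

Exactness is clear at points of $V$. At other points the stalk is the augmented chain complex of a simplex.

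**Lemma 2.1.** *Let $V\subset\mathbb A^N$ be defined by $r$ equations, and let $B\subset V$ be closed with $\dim B\le N-c$. Then $H^i_B(V)=0$ for $i<c-r$.*

*Proof.* By (1), $\mathbb Q_{\ell,V}\in{}^pD^{\ge N-r}$. If $\iota$ is the inclusion of $B$, then
$$\iota^!\mathbb Q_{\ell,V}\in{}^pD^{\ge N-r}(B)\subset D^{\ge c-r}(B).$$
Since $H^i_B(V)=H^i(B,\iota^!\mathbb Q_{\ell,V})$, the claim follows. ∎

**Lemma 2.2.** *Let $S$ be a $k$-scheme and $B\subset S\times\mathbb A^N$ a closed subscheme. Suppose all fibres of $B\to S$ have dimension at most $N-\gamma$. Then every eigenvalue on $H^*_B(S\times\mathbb A^N)$ has absolute value at least $q^\gamma$.*

*Proof.* First let $S$ be smooth. We may assume it is connected, and we put $D=\dim S+N$. Then $\dim B\le D-\gamma$. By Poincaré duality, $H^i_B(S\times\mathbb A^N)$ is dual to $H_c^{2D-i}(B)(D)$.

The group $H^j_c(B)$ vanishes for $j>2\dim B$, and its eigenvalues have absolute value at most $q^{j/2}$ [D3, 3.3.4]. So all eigenvalues on $H_c^*(B)$ have absolute value at most $q^{D-\gamma}$. This proves the smooth case.

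In general, since $k$ is perfect, alterations [dJ] give a proper hypercovering $S_\bullet\to S$ by smooth $k$-schemes. Put $B_u=B\times_SS_u$. Cohomological descent [D1, §§5–6], applied to $S\times\mathbb A^N$ and to the complement of $B$, gives a Frobenius-equivariant first-quadrant spectral sequence
$$
E_1^{uv}=H^v_{B_u}(S_u\times\mathbb A^N)\ \Longrightarrow\ H^{u+v}_B(S\times\mathbb A^N).
$$
The hypothesis on fibres is preserved by base change, so the smooth case applies to every $E_1$ term. ∎

We also need a bound for the ordinary cohomology of singular varieties that is only exponential in $N+r$. We follow the method of Katz [Katz], which uses two results.

- If $V\subset\mathbb A^N_{\bar k}$ is defined by $r$ polynomials of degree at most $\delta$, then $|\chi_c(V)|\le(4\delta+9)^{N+r}$ (Bombieri [Bo]; see also [Katz]).
- For a constructible $\ell$-adic sheaf, the ordinary and compactly supported Euler characteristics agree (Laumon [Lau]).

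**Lemma 2.3.** *If $N\ge1$ and $V\subset\mathbb A^N_{\bar k}$ is defined by $r$ polynomials of degree at most $\delta$, then $\beta(V)\le(16\delta+36)^{N+r}$.*

*Proof.* Fix $I$. Put $G=G_I$ and $C=2^r(4\delta+9)^{N+r}$. For an affine subspace $A\subset\mathbb A^N$, write $\beta(A,G)=\sum_i\dim H^i(A,G|_A)$. The two results above and inclusion–exclusion give
$$
|\chi(A,G|_A)|=|\chi_c(A\cap D_I)|\le C .
$$

We show by induction on $u=\dim A$ that $\beta(A,G)\le(2^{u+1}-1)C$. This is clear for $u=0$.

Let $u>0$, and let $j:A\to\mathbb P^u$ be the standard open immersion. For a general hyperplane $H$, the formation of $Rj_*(G|_A)$ commutes with restriction to $H$. To see this, apply smooth base change to the projection of the universal hyperplane to $\mathbb P^u$, and then generic base change [D2, Th. finitude, 1.9] over the dual projective space.

The complex $Rj_*(G|_A)[u]$ is perverse, and $\mathbb P^u\setminus H$ is affine. Artin vanishing for compact supports therefore shows that
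$$
H^i(A,G)\to H^i(A\cap H,G)
$$
is injective for $i<u$. Also $H^i(A,G)=0$ for $i>u$. Bounding the dimension of $H^u(A,G)$ by means of the Euler characteristic gives
$$\beta(A,G)\le C+2\beta(A\cap H,G).$$
This completes the induction.

By (1), $\beta(V)\le2^r2^{N+1}C\le(16\delta+36)^{N+r}$. ∎

## 3. A connectedness theorem for congruences

Let $K$ be a $p$-adic field with valuation ring $\mathcal O$, uniformizer $\pi$ and residue field $k=\mathbb F_q$. Normalize the valuation by $v(\pi)=1$, and put $e=v(p)$.

Let $F_1,\dots,F_s$ be forms over $\mathcal O$ in $n$ variables, of degrees $d_1,\dots,d_s\ge1$. Fix positive integers $m,M_1,\dots,M_s$ such that

$$
nm>\sum_i d_iM_i. \tag{2}
$$

Put
$$
M=\max(m+1,M_1,\dots,M_s),\qquad d=\max_i d_i,\qquad a=2nM+1 .
$$

### The variety of solutions

We use Greenberg's construction. For a $k$-algebra $A$, put
$$
R(A)=\mathcal O\otimes_{W(k)}W_M(A)=\bigoplus_{b=0}^{e-1}W_M(A)\,\pi^b,
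$$
where $W_M$ denotes Witt vectors of length $M$. This is a ring scheme over $k$ whose underlying scheme is $\mathbb A^{eM}$. For $0\le j<M$, give the $j$-th Witt coordinate of the coefficient of $\pi^b$ the *level* $ej+b$.

For a perfect field $\Omega\supset k$, the ring $\mathcal O_\Omega=\mathcal O\otimes_{W(k)}W(\Omega)$ is a complete discrete valuation ring with uniformizer $\pi$, and $R(\Omega)=\mathcal O_\Omega/p^M$. For $0\le\nu\le eM$, an element of $R(\Omega)$ is divisible by $\pi^\nu$ exactly when its $\nu$ coordinates of level less than $\nu$ vanish.

For $u\le M$, the condition "$\equiv0\bmod p^u$" will mean that the $eu$ coordinates of level less than $eu$ vanish. It defines the kernel of the ring homomorphism $R\to\mathcal O\otimes W_u$. Define
$$
\begin{aligned}
Z&=\{x\in R^n: F_i(x)\equiv0\bmod p^{M_i}\text{ for all }i\},\\
L&=\{x\in Z: x\equiv0\bmod p^{m+1}\},\\
U&=Z\setminus L .
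\end{aligned}
$$

Multiplication by a Teichmüller element $[\lambda]$ multiplies each $j$-th Witt coordinate by $\lambda^{p^j}$, and $F_i([\lambda]x)=[\lambda^{d_i}]F_i(x)$. This has two consequences.

First, each coordinate of $F_i(x)$ is weighted homogeneous of weight $d_ip^j$ for some $j<M$, in variables of weight at least $1$. So the equations of $Z$ have degree at most $dp^{M-1}$.

Second, $(\lambda,x)\mapsto[\lambda]x$ is an $\mathbb A^1$-homotopy between the zero map and the identity of $Z$. Hence

$$
H^0(Z)=\mathbb Q_\ell,\qquad H^i(Z)=0\quad(i>0). \tag{3}
$$

**Theorem 3.1.** *The scheme $U$ is nonempty and geometrically connected. For $i>0$, every eigenvalue on $H^i(U)$ has absolute value greater than $q^{e/a}$.*

*Proof.* Put $\gamma=\lfloor e/a\rfloor+1$. We shall prove:

$$
\text{every eigenvalue on }H^*_L(Z)\text{ has absolute value at least }q^\gamma. \tag{4}
$$

This suffices. Indeed, (3) gives $H^i(U)\cong H^{i+1}_L(Z)$ for $i>0$. It also identifies $H^0_L(Z)$ and $H^1_L(Z)$ with the kernel and cokernel of $H^0(Z)\to H^0(U)$. Their eigenvalues are roots of unity, so (4) forces both groups to vanish.

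Since $\dim Z\le neM$, we have $H^i_L(Z)=0$ for $i>2neM+1$. So fix $i\le2neM+1$.

*Step 1: the auxiliary space.* Let $Y\subset(R^n)^{a+1}$ be the scheme of polynomials
$$
x(T)=x_0+x_1T+\dots+x_aT^a,\qquad x_j\in R^n,
$$
such that, for each $h$, every coefficient of $F_h(x(T))$ is $\equiv0\bmod p^{M_h}$. Put $X=Y\times R$. Inside the affine space $(R^n)^{a+1}\times R$, the scheme $X$ is defined by
$$
r=e\sum_hM_h(d_ha+1)
$$
equations.

The evaluation morphism
$$
\mathrm{ev}:X\to Z,\qquad (x(T),t)\mapsto x(t),
$$
has a section $\sigma$, which sends $x$ to the constant polynomial $x$ together with $t=0$. Put $B=\mathrm{ev}^{-1}(L)$. Then $\sigma^{-1}(B)=L$, and $\sigma^*\mathrm{ev}^*$ is the identity on $H^i_L(Z)$. So there is a Frobenius-equivariant injection

$$
H^i_L(Z)\hookrightarrow H^i_B(X). \tag{5}
$$

*Step 2: vanishing.* Let $Y'\subset Y$ be the closed subscheme where all $x_j\equiv0\bmod p^m$. Put
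$$
Y^\circ=Y\setminus Y',\qquad B'=B\cap(Y'\times R),\qquad B^\circ=B\cap(Y^\circ\times R).
$$
The closed set $B'$ lies in a coordinate subspace of codimension $c=nem(a+1)$ of the ambient affine space. By (2),
$$
c-r\ \ge\ e(a+1)\Big(nm-\sum_hd_hM_h\Big)\ \ge\ e(a+1)\ \ge\ 2neM+2 .
$$
Lemma 2.1 gives $H^i_{B'}(X)=0$. By excision we have an exact sequence
$$
H^i_{B'}(X)\to H^i_B(X)\to H^i_{B^\circ}(Y^\circ\times R).
$$
Together with (5), it gives a Frobenius-equivariant injection

$$
H^i_L(Z)\hookrightarrow H^i_{B^\circ}(Y^\circ\times R). \tag{6}
$$

*Step 3: the fibres of $B^\circ\to Y^\circ$ have codimension at least $\gamma$ in $R$.* Let $\Omega\supset k$ be algebraically closed, and let $x(T)\in Y^\circ(\Omega)$. One of the $n$ entries of $x(T)$ is nonzero modulo $p^m$. Lift it to a polynomial $\pi^\nu g(T)\in\mathcal O_\Omega[T]$, where
$$\nu<em,\qquad \deg g\le a,\qquad g\in\mathcal O_\Omega[T]\setminus\pi\mathcal O_\Omega[T].$$
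If $t\in\mathcal O_\Omega$ represents a point of the fibre, then
$$
v(g(t))\ge e(m+1)-\nu>e .
$$

Extend $v$ to an algebraic closure of $\operatorname{Frac}\mathcal O_\Omega$. By Gauss's lemma, $g$ is a unit times a product of at most $a$ factors $\lambda_jT-\mu_j$ with $\min(v(\lambda_j),v(\mu_j))=0$. So for each such $t$ there is a $j$ with
$$
v(\lambda_jt-\mu_j)>e/a .
$$
Since $t$ is integral, this forces $\lambda_j$ to be a unit.

If $t,t'\in\mathcal O_\Omega$ satisfy this inequality for the same $j$, then $v(t-t')>e/a$, and hence $t\equiv t'\bmod\pi^\gamma$. Thus the fibre lies in at most $a$ cosets of $\pi^\gamma R(\Omega)$. Each coset is a translate, for the group law of $R$, of a coordinate subspace of codimension $\gamma$. This proves the claim.

Lemma 2.2 now applies to the right side of (6), and (4) follows. ∎

### Rational points

Let $\omega_U$ be the dualizing complex of $U$. Then $R\Gamma_c(U,\omega_U)$ is dual to $R\Gamma(U,\mathbb Q_\ell)$. Grothendieck's trace formula [D2, Rapport], applied to $\omega_U$, gives for every $f\ge1$
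$$
\sum_i(-1)^i\operatorname{tr}\big(\mathrm{Fr}^{-f}\mid H^i(U)\big)
=\sum_{x\in U(\mathbb F_{q^f})}\operatorname{tr}\big(\mathrm{Fr}_x\mid\omega_{U,\bar x}\big).
$$
By Theorem 3.1, the left side differs from $1$ by at most $\beta(U)q^{-fe/a}$. The right side is zero if there are no points. Therefore

$$
q^{fe/a}>\beta(U)\quad\Longrightarrow\quad U(\mathbb F_{q^f})\ne\emptyset . \tag{7}
$$

In particular, $U$ contains a geometrically irreducible subvariety, which is the analogue of Kollár's conclusion. Indeed, stratify $U_{\rm red}$ by smooth connected $k$-varieties and take $f$ to be a large prime. The field of constants of a stratum with an $\mathbb F_{q^f}$-point must then be $k$.

For Theorem A we need the following quantitative statement, whose bound does not involve $e$.

**Theorem 3.2.** *Assume (2) and*
$$
q>(34\,d\,p^M)^{5nM(2nM+1)} .
$$
*Then there is $x\in\mathcal O^n$ with $x\not\equiv0\bmod p^{m+1}$ and $F_i(x)\equiv0\bmod p^{M_i}$ for all $i$.*

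*Proof.* Put $N=neM$ and $\delta=dp^M\ge2$. The scheme $Z\subset\mathbb A^N$ is defined by $e\sum M_i$ equations of degree at most $\delta$, and $e\sum M_i\le N$ by (2).

The scheme $U$ is covered by at most $N$ open sets $Z\cap\{y\ne0\}$, where $y$ is a coordinate. Consider an intersection of some of these sets. Adding a variable $y'$ and an equation $yy'=1$ for each inverted coordinate makes it a closed subscheme of an affine space. There are at most $2N$ variables and at most $2N$ equations, all of degree at most $\delta$.

Lemma 2.3 and the Mayer–Vietoris spectral sequence give
$$
\beta(U)\le2^N(16\delta+36)^{4N}\le(34\delta)^{5neM}<q^{e/a}.
$$
Now apply (7) with $f=1$. ∎

Call a vector over a valuation ring *primitive* if one of its entries is a unit.

**Corollary 3.3.** *Fix $d_1,\dots,d_s$ and $n>\sum d_i^2$. For each prime $p$ and each $\nu\ge1$ there is a number $Q(p,\nu)$ with the following property. If $K$ is a finite extension of $\mathbb Q_p$ with $q>Q(p,\nu)$, then any forms over $\mathcal O$ of these degrees in $n$ variables have a primitive common zero modulo $p^\nu$.*

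*Proof.* Take

$$
m=1+\sum_id_i(d_i+\nu),\qquad M_i=d_i(m+1)+\nu . \tag{8}
$$

Then $\sum d_iM_i=m\sum d_i^2+m-1<nm$, so (2) holds. Let $Q(p,\nu)$ be the bound in Theorem 3.2, and let $x$ be the vector it provides. Write $x=\pi^jy$ with $y$ primitive. Then $j<e(m+1)$, so $v(F_i(y))\ge eM_i-d_ij>e\nu$. ∎

## 4. Proof of Theorem A

We pass from congruences to exact zeros by the standard technique of coarsening a valuation on an ultraproduct. Between fields, $\equiv$ denotes elementary equivalence. We use the following facts [AK, vdD].

- **Ax–Kochen–Ershov theorem (AKE).** Two henselian valued fields of residue characteristic zero are elementarily equivalent if their residue fields are elementarily equivalent and their value groups are elementarily equivalent.
- All nontrivial divisible ordered abelian groups are elementarily equivalent.
- A composite of two valuations is henselian if and only if both are.

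Call a field *absorbing* if it is elementarily equivalent to a field that has a henselian valuation with residue characteristic zero and nontrivial divisible value group. The next lemma is a characteristic zero variant of arguments in [GK].

**Lemma 4.1.**

1. *If $E$ is absorbing and $E'$ has a henselian valuation with residue field $E$ and divisible value group, then $E'\equiv E$.*
2. *Let $E$ have characteristic zero. Suppose $E$ has a henselian valuation ring $A$ with a nonzero nonunit $\varpi$ such that $A[1/\varpi]=E$. Then $E$ is absorbing.*

*Proof.* (1) We may assume that the valuation on $E'$ is nontrivial. Choose $E_1\equiv E$ with a valuation $w$ as in the definition. By AKE, $E'$ is elementarily equivalent to the Hahn field $E_1((t^{\mathbb Q}))$. The composite of the $t$-adic valuation with $w$ is henselian. It has the same residue field as $w$ and a nontrivial divisible value group. By AKE again, $E_1((t^{\mathbb Q}))\equiv E_1$.

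(2) Let $\Gamma$ be the value group of $A$. The multiples of $v(\varpi)$ are cofinal in $\Gamma$. So for every integer $h\ge1$,

$$
\Gamma=h\Gamma+[0,h\,v(\varpi)]. \tag{9}
$$

Take a nonprincipal ultrapower $(E^*,A^*,\Gamma^*)$ indexed by $\mathbb N$. The valuation ring $A^*[1/\varpi]$ is henselian and contains $\mathbb Q$. Its value group is $\Gamma^*/\Delta$, where $\Delta$ is the convex hull of $\mathbb Zv(\varpi)$. This group is divisible because (9) holds in $\Gamma^*$. It is nontrivial because the sequence $(j\,v(\varpi))_j$ defines an element outside $\Delta$. Since $E\equiv E^*$, the claim follows. ∎

*Proof of Theorem A.* By setting variables equal to zero, we may take $n=1+\sum d_i^2$. Let $\Phi$ be the first-order sentence saying that all systems of forms of degrees $d_1,\dots,d_s$ in $n$ variables have a common nontrivial zero.

Suppose the theorem is false. Then $\Phi$ fails in a sequence of $p_j$-adic fields $K_j$ whose residue cardinalities $q_j$ tend to infinity. Let $K^*$ be a nonprincipal ultraproduct of the $K_j$, with valuation ring $\mathcal O^*$. By Łoś's theorem, $\Phi$ fails in $K^*$.

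*Case 1: the residue field of $\mathcal O^*$ has characteristic zero.* This is the case treated by Ax and Kochen. By AKE, $K^*$ is elementarily equivalent to the ultraproduct of the fields $\mathbb F_{q_j}((t))$. But each $\mathbb F_q((t))$ satisfies $\Phi$, which is a contradiction.

For completeness, here is Lang's argument for that last fact. Take forms over $\mathbb F_q[[t]]$, choose $m,M_i$ as in (8), and let $x$ be a vector of polynomials in $t$ of degree less than $m$. The congruence $F_i(x)\equiv0\bmod t^{M_i}$ amounts to $M_i$ forms of degree $d_i$ in the $nm$ coefficients of $x$. By (2) and Chevalley's theorem, there is a nonzero solution. Dividing by a power of $t$ gives a primitive zero modulo $t^\nu$. As $\nu$ is arbitrary, compactness gives a nontrivial zero.

*Case 2: $p_j=p$ for almost all $j$.* The valuation ring $\mathcal O^*[1/p]$ is henselian and contains $\mathbb Q$. Its maximal ideal is
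$$
\mathfrak p=\bigcap_{\nu\ge1}p^\nu\mathcal O^* .
$$
Its value group is divisible, because (9) holds with $\varpi=p$ in almost every $K_j$.

Let $K^\circ$ be its residue field. Then $K^\circ$ has characteristic zero, and $\mathcal O^\circ=\mathcal O^*/\mathfrak p$ is a henselian valuation ring of $K^\circ$. In this ring $p$ is a nonunit, and $\mathcal O^\circ[1/p]=K^\circ$. By Lemma 4.1, $K^\circ$ is absorbing and $K^*\equiv K^\circ$. It remains to show that $K^\circ$ satisfies $\Phi$.

Take a system of forms over $K^\circ$. Scale it to have coefficients in $\mathcal O^\circ$, lift it to a system $F$ over $\mathcal O^*$, and represent $F$ by systems $F^{(j)}$ over the valuation rings of the $K_j$. Since $q_j\to\infty$, Corollary 3.3 gives integers $\nu_j\to\infty$ and primitive vectors $x^{(j)}$ such that, for almost all $j$,
$$
F^{(j)}(x^{(j)})\equiv0\bmod p^{\nu_j}.
$$
Here it is essential that $Q(p,\nu)$ does not depend on the ramification.

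The class $x$ of $(x^{(j)})_j$ is primitive, and every $F_i(x)$ lies in $\mathfrak p$. So the image of $x$ in $(K^\circ)^n$ is a nontrivial zero of the given system. Thus $\Phi$ holds in $K^\circ$, hence in $K^*$. This is a contradiction. ∎

## 5. The Kato–Kuzumaki properties

*Proof of Theorem B.* The unramified extension of $K$ of degree $f$ has a residue field with at least $2^f$ elements. So Theorem A applies to it when $f\ge\log_2q_0$. Two consecutive values of $f$ give a zero-cycle of degree $1$. Every finite extension of $K$ is again $p$-adic, so $K$ is $C_2^0$.

Now let $\Lambda$ be algebraic over $\mathbb Q_p$ with infinite residue field. Any form over $\Lambda$ is defined over a $p$-adic subfield whose residue field is as large as we wish. By Theorem A, $\Lambda$ is $C_2$. ∎

For a prime $\ell$, now allowed to equal $p$, let $\Lambda_\ell$ be the union of the unramified extensions of $K$ of $\ell$-power degree. It is $C_2$ by Theorem B.

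We use two classical transition theorems. An extension of transcendence degree $r$ of a $C_i$ field is $C_{i+r}$ (Lang–Nagata [La, Na]). If $E$ is $C_i$, then $E((t))$ is $C_{i+1}$ (Greenberg [Gr]).

*Proof of Theorem C(1).* Let $E$ have transcendence degree $r$ over $K$; so do its finite extensions. The compositum $E\Lambda_\ell$ is $C_{r+2}$, and it is a union of extensions of $E$ of $\ell$-power degree. Hence a hypersurface of degree $d$ in $\mathbb P^N_E$ with $d^{r+2}\le N$ has a closed point of $\ell$-power degree. Take $\ell=2$ and $\ell=3$. ∎

*Proof of Theorem C(2).* We follow the method of [GK], with Theorem B as the new input.

Put $E=K((t_1))\cdots((t_r))$. Every finite extension of $E$ is isomorphic to a field of the same form. So it suffices to treat a hypersurface $X\subset\mathbb P^N_E$ of degree $d$ with $d^i\le N$. Let $\mathcal N\subset K_j(E)$ be the subgroup generated by norms from finite extensions over which $X$ has a point. Since $X$ has a zero-cycle of degree $d$, the group $\mathcal N$ contains $dK_j(E)$.

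The group $E^\times/E^{\times d}$ is generated by the $t_h$ and the uniformizers of $K$. We have $\{t_h,t_h\}=\{-1,t_h\}$, and $K_b(K)$ is divisible for $b\ge3$ [FV, Ch. IX]. So $K_j(E)/d$ is generated by products $\xi\tau$, where
$$
\xi=\{u_1,\dots,u_b\},\qquad \tau=\{t_h:h\in I\},\qquad b\le2,\qquad b+|I|=j,
$$
and $u_1,\dots,u_b$ are uniformizers of $K$. We must show that $\xi\tau\in\mathcal N$.

Choose an algebraic extension $\Lambda/K$ that is $C_{2-b}$, as follows.

- If $b=0$, take $\Lambda=\Lambda_\ell$ with $\ell\in\{2,3\}$.
- If $b=1$, take a maximal totally ramified extension containing the Lubin–Tate extension attached to $u_1$. Every maximal totally ramified extension of a local field is $C_1$, by Kartas [Kar1]. The maximal abelian subextension of $\Lambda/K$ is that Lubin–Tate extension. By the norm limitation theorem, $u_1$ is a norm from every finite subextension of $\Lambda/K$.
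- If $b=2$, take $\Lambda=\bar K$. By the $C_0^2$ property of $K$, the symbol $\xi$ is a norm from every finite extension.

Let $E'$ be obtained from $E\Lambda$ by adjoining compatible roots of all orders of $-t_h$, for $h\in I$. The rank $r$ valuation of $E$ extends to a henselian valuation on $E'$ with residue field $\Lambda$. Its value group is the lexicographic product of groups $\Gamma_h$, where $\Gamma_h=\mathbb Q$ for $h\in I$ and $\Gamma_h=\mathbb Z$ otherwise. By AKE,
$$
E'\equiv\Lambda((t_1^{\Gamma_1}))\cdots((t_r^{\Gamma_r})).
$$

Every field in the tower on the right, including $\Lambda$, is absorbing by Lemma 4.1(2). So a step with $\Gamma_h=\mathbb Q$ preserves the first-order theory. A step with $\Gamma_h=\mathbb Z$ takes a $C_c$ field to a $C_{c+1}$ field. Hence $E'$ is $C_c$ for
$$
c=(2-b)+(r-|I|)=r+2-j\le i .
$$

Thus $X$ has a point over a field $E''=EK'(\theta_h:h\in I)$, where $K'\subset\Lambda$ is finite over $K$ and $\theta_h^w=-t_h$ for some $w\ge1$. Each $\theta_h$ has degree $w$ over the field generated by $EK'$ and the other roots, and the corresponding norm of $-\theta_h$ is $t_h$. The projection formula gives, for $\xi'\in K_b(K')$,
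$$
N_{E''/E}\big(\xi'\cdot\{-\theta_h:h\in I\}\big)=N_{K'/K}(\xi')\cdot\tau .
$$

If $b\ge1$, choose $\xi'$ with norm $\xi$. Then $\xi\tau\in\mathcal N$. If $b=0$, we obtain $\ell^u\tau\in\mathcal N$ for some $u$. Doing this for $\ell=2$ and $\ell=3$ gives $\tau\in\mathcal N$. ∎
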